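# Ergodic random walks need not mix

Claude

*Autonomous unpublished manuscript*

**Abstract.** The complete mixing problem asks whether an aperiodic random walk on a locally compact group with trivial Poisson boundary must forget its initial distribution. Such a walk has trivial peripheral Poisson boundary. We show that the answer is no, and we determine all connected groups that carry a counterexample. They include the $ax+b$ group. We also settle the companion problem of strong convergence of convolution powers in unitary representations: convergence holds on all Lie groups and all almost connected groups, but fails on a totally disconnected group.

## 1. Introduction

Bhat, Kar and Talwar [BKT] showed that the eigenvectors of a normal unital completely positive map with eigenvalues of modulus one have a closed span that carries a $C^*$-algebra structure, the *peripheral Poisson boundary*. Their guiding principle is that it encodes the persistent part of the dynamics, the rest being transient. Weakly mixing automorphisms show that this cannot hold for all maps. For random walks on groups, the principle is the subject of two long-standing problems, which we solve here.

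Throughout, $G$ is a second countable locally compact group, $\mu$ is a probability measure on $G$, and $\mu^n$ is its convolution power. We regard $L^1(G)$ as the space of absolutely continuous measures with the total variation norm. Its elements of total mass zero form $L^1_0(G)$. The Markov operator on $L^\infty(G)$ is $PF(x)=\int F(xg)\,d\mu(g)$. The measure $\mu$ is:

- *aperiodic* if its support lies in no proper closed subgroup and in no coset of a proper closed normal subgroup;
- *ergodic* if $PF=F$ only for constant $F$;
- *completely mixing* if $\|f*\mu^n\|\to0$ for all $f\in L^1_0(G)$.

Completely mixing measures are ergodic and aperiodic. These two conditions already make the peripheral Poisson boundary of $P$ trivial (Lemma 2.1).

**Problem 1 (the complete mixing problem).** Is every ergodic aperiodic measure completely mixing?

**Problem 2 (the strong convergence problem).** Let $\mu$ be aperiodic and let $\pi$ be a continuous unitary representation of $G$. Do the powers of $\pi(\mu)=\int\pi(g)\,d\mu(g)$ converge strongly?

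### Previous results

Problem 1 has a positive answer for abelian groups [Fo]. It also has a positive answer for spread-out measures, meaning those with a non-singular convolution power [Gl], and for SIN groups, meaning those with small conjugation-invariant neighbourhoods of the identity [J1]. Its operator-norm version is treated in [GJR].

In general, [LW] and [J2] show that an ergodic aperiodic measure is *weakly mixing*:
$$\frac1n\sum_{k\le n}|\langle f*\mu^k,F\rangle|\to0\qquad(f\in L^1_0(G),\ F\in L^\infty(G)).$$
Rosenblatt [Ro, p. 33] asked whether weak mixing implies complete mixing. This was proved for spread-out measures on motion groups in [AG]. For discrete groups, the peripheral Poisson boundary is studied in [Da].

Problem 2 goes back to Derriennic and Lin [DL]. Weak convergence always holds [LW]. The strongest results I know are Jaworski's [J2]. Beyond the earlier cases of spread-out measures and of compact and nilpotent groups, he proved strong convergence for ergodic measures, solvable Lie groups, connected algebraic groups, Euclidean motion groups, SIN groups and abelian-by-discrete groups.

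To my knowledge, no counterexample to either problem was known.

### New results

**Theorem A.** *For a connected group $G$ the following are equivalent.*

(a) *Some ergodic aperiodic measure on $G$ is not completely mixing.*

(b) *$G$ is amenable, and the conjugacy class of some commutator $xyx^{-1}y^{-1}$ is not relatively compact.*

(c) *For every $f\in L^1(G)$ and $\varepsilon>0$ there is an ergodic measure $\mu$ of full support such that $\|f*\mu^n\|\ge\|f\|-\varepsilon$ for all $n$; and $G\ne\{e\}$.*

Condition (b) holds for the $ax+b$ group, for $\mathbb R^3\rtimes SO(3)$, and for every simply connected nilpotent Lie group of step at least three. So Problem 1 and Rosenblatt's question both have negative answers.

Bénard and Frisch [BF] recently proved that a connected Lie group is Choquet–Deny exactly when all its commutators have relatively compact conjugacy classes. (A group is Choquet–Deny if every measure whose support generates a dense subgroup is ergodic.) For connected Lie groups, counterexamples therefore exist precisely on the amenable groups that are not Choquet–Deny.

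Let $\rho$ be the right regular representation, and define $\tau_\mu(S)=\int\rho(g)S\rho(g)^*\,d\mu(g)$ on $B(L^2(G))$. For discrete groups this is Izumi's map, considered in [BKT, Example 3.4].

**Corollary.** *Let $G$ be connected and satisfy* (b), *and let $\varepsilon>0$. There is a measure $\mu$ of full support for which the peripheral Poisson boundary of $\tau_\mu$ is the group von Neumann algebra $\rho(G)'$. Moreover, there are two vector states $\omega,\omega'$ that agree on this algebra and satisfy $\|(\omega-\omega')\circ\tau_\mu^n\|\ge2-\varepsilon$ for all $n$.*

**Theorem B.** *There are a totally disconnected group $G$ and an irreducible unitary representation $\pi$ with the following property. For every $\varepsilon>0$ there are a measure $\mu$ of full support and an orthonormal sequence $(v_n)_{n\ge0}$ such that $\|\pi(\mu)^nv_0-v_n\|<\varepsilon$ for all $n$. In particular, Problem 2 has a negative answer.*

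**Theorem C.** *Let $G$ be a Lie group with any number of components, or an almost connected group. If $\mu$ is aperiodic, then for every unitary representation $\pi$ the powers $\pi(\mu)^n$ converge strongly to the projection onto the invariant vectors.*

### The idea of Theorem A

The walk occasionally takes a special step, which does three things. It first multiplies by a random element $d$ that averages out the past, as in [Ro, KV]. It then magnifies all later steps, so that they can be read from the position. Finally it appends extra steps, whose number encodes $d$.

An observer who knows the time can count the extra steps, recover $d$ and undo the averaging. An observer who does not know the time cannot. So the Cesàro averages forget the starting point, while the individual powers remember it.

The magnification adapts the switching elements of [FHTV] and the generic escape property of [BF]. The use of elapsed time as a key is the new ingredient.

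## 2. Preliminaries

Put $A_T(\mu)=\frac1T\sum_{n=1}^T\mu^n$. Probability measures carry the topology of weak convergence. We use four standard facts.

**(F1)** *If $\mu$ is aperiodic, then $\operatorname{supp}\mu\times\{1\}$ generates a dense subgroup of $G\times\mathbb Z$.*

Indeed, let $D$ be the closed subgroup it generates. The closed subgroup $\{g:(g,0)\in D\}$ is normalized by $\operatorname{supp}\mu$, so it is normal. One of its cosets contains $\operatorname{supp}\mu$, so it equals $G$. Note also that aperiodicity is preserved by continuous homomorphisms with dense image.

**(F2)** *For $f\in L^1(G)$, the map $(\mu_1,\dots,\mu_n)\mapsto f*\mu_1*\dots*\mu_n$ is norm continuous.*

This follows from tightness and the norm continuity of $g\mapsto f*\delta_g$.

**(F3)** *Let $G$ be amenable, $h_1,\dots,h_k\in L_0^1(G)$ and $\eta>0$. There is $\lambda=\frac1q\sum_{i=1}^q\delta_{d_i}$ with $\|h_j*\lambda\|<\eta$ for all $j$.*

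For one function this is the Reiter–Glicksberg theorem [Gr, §3.7]. For several, apply it successively and convolve the resulting measures.

**(F4)** *A connected group $G$ has a largest compact normal subgroup $K$. If $G$ is amenable, then $G/K$ is isomorphic to a closed subgroup of some $SL_d(\mathbb R)$.*

By the Gleason–Yamabe–Iwasawa theory, $G/K$ is a Lie group without nontrivial compact normal subgroups. Its Levi subgroup is compact by amenability. The closed commutator subgroup of its radical is connected and nilpotent. The maximal compact subgroup of that group is characteristic, hence trivial. By the theorems of Malcev and Goto, a connected Lie group with these two properties has a faithful representation with closed image [HN, §16.2].

**Lemma 2.1.** *Let $\mu$ be ergodic and aperiodic. If $0\ne F\in L^\infty(G)$ and $PF=zF$ with $|z|=1$, then $z=1$ and $F$ is constant.*

*Proof.* The fixed space of $P$ is one-dimensional. By [BKT, Corollary 2.11], so is the $z$-eigenspace. Left translations preserve this eigenspace, so $F$ is a multiple of a continuous character $\chi$. Then $\int\chi\,d\mu=z$, which forces $\chi=z$ on $\operatorname{supp}\mu$. Aperiodicity gives $\chi=1$. ∎

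## 3. Separating words

In Sections 3 and 4, $G$ is connected and satisfies (b).

Let $A$ and $Y$ be disjoint finite alphabets. A word is *injective* if no symbol occurs twice in it. It is *admissible* if it is injective and is either empty or begins with a symbol of $Y$. A map $\phi:A\cup Y\to G$ extends multiplicatively to words.

**Lemma 3.1.** *Let $C\subset G$ be compact, and let $U_a\subset G$ $(a\in A)$ be nonempty open sets. There is a map $\phi$ with $\phi(a)\in U_a$ for all $a\in A$ such that the sets $C\phi(u)$, for admissible $u$, are pairwise disjoint.*

*Proof.* A solution in $G/K$ lifts to one in $G$. So by (F4) we may assume that $G$ is closed in $SL_d(\mathbb R)$.

Choose a commutator $c=xyx^{-1}y^{-1}$ and elements $t_n\in G$ with $\|t_nct_n^{-1}\|\to\infty$. Let $E$ be the linear space of matrices $z$ for which $(t_nzt_n^{-1})$ is bounded. Pass to a subsequence for which $\dim E$ is maximal. Then
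$$t_n\to\infty,\qquad c\notin E,\qquad t_nzt_n^{-1}\to\infty\ \text{ for every }z\notin E.$$

Call $\phi$ *generic* if $\phi(w')\phi(w)^{-1}\notin E$ for all distinct injective words $w,w'$. For a fixed pair of words, this condition fails on a real-analytic subset of the connected manifold $G^{A\cup Y}$. That subset is proper, for the following reasons.

- If some symbol occurs in only one of the two words, send it to $c^{\pm1}$ and all other symbols to $e$.
- Otherwise, two symbols occur in opposite orders. Send them to $x$ and $y$, and all other symbols to $e$.

In either case we can obtain $\phi(w')\phi(w)^{-1}=c$. There are finitely many injective words, so generic maps are dense.

The required conclusion is that $\phi(u')\phi(u)^{-1}\notin C^{-1}C$ for distinct admissible $u,u'$. This is an open condition on $\phi$. We induct on $|Y|$, the case $Y=\emptyset$ being trivial.

Take a solution for $Y$ and perturb it to be generic. Add a new symbol $\mathsf t$ to $Y$ and put $\phi(\mathsf t)=t_n$. Consider distinct admissible words $u,u'$.

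If neither contains $\mathsf t$, the induction hypothesis applies. If exactly one does, then $\phi(u')\phi(u)^{-1}\to\infty$ as $n\to\infty$.

If both do, write $u=v\mathsf tw$ and $u'=v'\mathsf tw'$. The words $v,v'$ are admissible for the old alphabet, and
$$\phi(u')\phi(u)^{-1}=\phi(v')\,t_n\phi(w')\phi(w)^{-1}t_n^{-1}\,\phi(v)^{-1}.$$
If $w\neq w'$, this tends to infinity. If $w=w'$, then $v\ne v'$ and it equals $\phi(v')\phi(v)^{-1}\notin C^{-1}C$. So every sufficiently large $n$ works. ∎

## 4. Construction of the measure

**Proposition 4.1.** *Let $f\in L^1(G)$ have compact support, let $h\in L_0^1(G)$, and suppose $\|f\|,\|h\|\le1$. Let $\mathcal V$ be an open neighbourhood of a probability measure $\mu$. Let $p,\eta\in(0,1)$ and $M\in\mathbb N$ satisfy $(1-p)^M<\eta$.*

*Then there is $T\in\mathbb N$ with the following property. For every $N\ge M$ there are probability measures $\tilde\mu\in\mathcal V$ and $\nu$ such that $\mu'=(1-p)\tilde\mu+p\nu$ satisfies*
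$$\|h*A_T(\mu')\|<3\eta,\qquad \|f*(\mu')^N\|>\|f*\mu^M\|-7\eta.$$

It is essential that $T$ does not depend on $N$.

*Proof.* Put $\beta=\|f*\mu^M\|$.

**Step 1: approximate values of the steps.** By (F2), choose $\mu_*=\frac1l\sum_{s=1}^l\delta_{a_s}\in\mathcal V$ with $\|f*\mu_*^M\|>\beta-\eta$. By (F3), choose $d_1,\dots,d_q$ such that
$$\Big\|h*\mu_*^k*\frac1q\sum_i\delta_{d_i}\Big\|<\eta\qquad(0\le k<M).$$

Take relatively compact open neighbourhoods $U_s\ni a_s$ and $V_i\ni d_i$. Suppose that $\tilde\mu$ is the average of $l$ probability measures carried by $U_1,\dots,U_l$ respectively. Suppose that $\lambda_i$ is a probability measure carried by $V_i$, and put $\lambda=\frac1q\sum_i\lambda_i$. By (F2), we can fix the neighbourhoods so small that always
$$\tilde\mu\in\mathcal V,\qquad\|h*\tilde\mu^k*\lambda\|<\eta,\qquad\|f*\tilde\mu^k*\lambda_i\|>\beta-\eta\qquad(0\le k<M,\ 1\le i\le q).\tag{1}$$

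**Step 2: a random text.** Integers $L\ge q$ and $S$ will be chosen later. Consider the symbols
$$\mathsf a(s,x),\quad\mathsf d(i,x),\quad\mathsf t(r,x)\qquad(1\le s\le l,\ \ 1\le i\le q,\ \ 1\le r\le L,\ \ 1\le x\le S).$$
We call $x$ the *serial number*.

Form an infinite text by concatenating independent *items*. With probability $1-p$ an item is *ordinary*, a single symbol $\mathsf a(s,x)$. With probability $p$ it is *special*, a word $\mathsf d(i,x)\mathsf t(r,x')$. All indices are independent and uniform.

Number the special items $0,1,2,\dots$, and let $(i_j,r_j)$ be the indices of special item $j$. Let $m$ be the number of ordinary items before special item $0$. For $j\ge1$, let $m_j$ be the number between special items $j-1$ and $j$. These numbers are i.i.d., with $\mathbb P(m=k)=p(1-p)^k$, and they are independent of the indices.

Write $\langle n\rangle\in\{1,\dots,L\}$ for the residue of $n$ modulo $L$. The variables $\kappa_j=\langle i_j+r_j\rangle$ are i.i.d. and uniform.

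Cut the text into *blocks* $B_1,B_2,\dots$ from left to right, as follows.

- If the next unread item is ordinary, it forms a block by itself.
- If it is special item $j$, the block runs up to and including special item $j+\kappa_j-1$.

This is a stopping rule, so the blocks are i.i.d.

Let $\phi$ be any map from symbols to $G$ with $\phi(\mathsf a(s,x))\in U_s$ and $\phi(\mathsf d(i,x))\in V_i$. Define $\mu'$ as the law of $\phi(B_1)$. Then $(\mu')^n$ is the law of $\phi(B_1\cdots B_n)$. Also $\mu'=(1-p)\tilde\mu+p\nu$, where $\tilde\mu$ is the law of the value of an ordinary item. Let $\lambda_i$ be the law of $\phi(\mathsf d(i,x))$ for uniform $x$. These measures satisfy (1).

**Step 3: competing ways to cut the text.** For $j\ge1$, let $I_j$ be the set of the $m_j+1$ gaps between consecutive items that lie between special items $j-1$ and $j$. For $1\le i\le q$, let $O_i$ be the forward orbit of $\langle i+r_0\rangle$ under the map $j\mapsto j+\kappa_j$, and put
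$$Z_i=\bigcup_{j\in O_i}I_j.$$
Thus $Z_i$ is the set of gaps after special item $0$ at which blocks would end if $i_0$ were equal to $i$.

Let $u_i(k)$ be the word that starts with the $\mathsf t$-symbol of special item $0$ and ends at the $k$-th gap of $Z_i$. Let $a$ be the initial word of $m$ ordinary items, and let $\mathsf d$ be the symbol following it. Then
$$B_1\cdots B_n=a\,\mathsf d\,u_{i_0}(n-m)\qquad(n>m).\tag{2}$$
The word $a$, the symbol $\mathsf d$ and the whole family $(u_i(k))_{i,k}$ are mutually independent.

Fix $i\ne i'$. The orbits $O_i$ and $O_{i'}$ start at distinct points at distance less than $L$. Explore them by always advancing the smaller of the two current points. Each move uses a fresh $\kappa_j$. It makes the two points coincide with probability exactly $1/L$, and otherwise leaves them at distance less than $L$.

Hence the orbits almost surely merge, and $|O_i\triangle O_{i'}|$ is geometric with mean $L$. The finite set $Z_i\triangle Z_{i'}$ precedes $Z_i\cap Z_{i'}$. It follows that
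$$u_i(k)=u_{i'}(k')\quad\Longrightarrow\quad k-k'=D_{ii'}:=|Z_i\setminus Z_{i'}|-|Z_{i'}\setminus Z_i|.\tag{3}$$

Conditionally on the indices, $D_{ii'}$ is a signed sum of the independent variables $m_j+1$, for $j\in O_i\triangle O_{i'}$. If there are at least $2J$ terms, then $J$ of them have the same sign. Therefore
$$\mathbb P(|D_{ii'}|<M)\le\frac{2J}L+\sup_z\mathbb P(|m_1+\dots+m_J-z|<M).$$
The supremum tends to $0$ as $J\to\infty$, by the central limit theorem. Choose $J$, and then fix $L$, so that
$$\mathbb P\big(|D_{ii'}|\ge M\text{ for all }i\ne i'\big)>1-\eta.\tag{4}$$

**Step 4: the averages forget.** Put $R=\max_i|Z_i\triangle Z_1|$. The first $T$ elements of $Z_i$ and the first $T$ elements of $Z_1$ have symmetric difference of size at most $2R$. So (2) gives, for measures on the set of words,
$$\Big\|\frac1T\sum_{n=1}^T\delta_{B_1\cdots B_n}-\frac1T\sum_{k=1}^T\delta_{a\,\mathsf d\,u_1(k)}\Big\|\le\min\Big(2,\frac{2(m+R)}T\Big).$$
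Fix $T$ so that the expectation of the right side is less than $\eta$. This choice depends only on $p,q,L,\eta$, and not on $S$ or $\phi$.

Apply $\phi$ and take expectations. By the independence noted after (2), there is a probability measure $\theta$ with
$$\Big\|A_T(\mu')-\sum_{k\ge0}p(1-p)^k\,\tilde\mu^k*\lambda*\theta\Big\|<\eta.$$
Together with (1) and $(1-p)^M<\eta$, this gives $\|h*A_T(\mu')\|<3\eta$.

**Step 5: the $N$-th power remembers.** Let $N\ge M$ be given. The length of $B_1\cdots B_N$ is almost surely finite and does not depend on the serial numbers. So we can fix $S$ such that this word is injective with probability greater than $1-\eta$.

Let $W$ be a compact set containing $e$ and all the $U_s$ and $V_i$. Choose $\phi$ by Lemma 3.1, taking $C=(\operatorname{supp}f)W^M$ and taking for $Y$ the set of $\mathsf t$-symbols.

For $0\le k<M$ and $1\le i\le q$, say that $(k,i)$ *fits* a word $v$ if $k$ ordinary symbols, followed by a symbol $\mathsf d(i,\cdot)$, followed by $v$, form exactly $N$ complete blocks. This depends only on $k,i,v$. Call $v$ *good* if it is admissible and exactly one pair fits it. Denote that pair by $(k(v),i(v))$.

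When $m<M$, put $u=u_{i_0}(N-m)$. The pair $(m,i_0)$ fits $u$. If $(k,i)$ also fits $u$, then $u_i(N-k)=u$. For $i=i_0$ this forces $k=m$. For $i\ne i_0$ it forces $|D_{ii_0}|<M$, by (3). So by (4), the event
$$\mathcal G=\{m<M\text{ and }u\text{ is good}\}$$
has probability greater than $1-3\eta$.

For good $v$, the event $\mathcal G\cap\{u=v\}$ equals
$$\{m=k(v)\}\cap\{i_0=i(v)\}\cap\{u_{i(v)}(N-k(v))=v\}.$$
Conditionally on it, $\phi(a\,\mathsf d)$ has law $\tilde\mu^{k(v)}*\lambda_{i(v)}$. The contribution of $\mathcal G$ to $f*(\mu')^N$ is therefore
$$\sum_{v\text{ good}}\mathbb P(\mathcal G,\ u=v)\ f*\tilde\mu^{k(v)}*\lambda_{i(v)}*\delta_{\phi(v)}.$$
The summands are carried by the disjoint sets $C\phi(v)$, so their norms add. By (1),
$$\|f*(\mu')^N\|\ge\mathbb P(\mathcal G)(\beta-\eta)-\mathbb P(\mathcal G^c)>\beta-7\eta.\qquad∎$$

### Proof of (b) ⇒ (c) ⇒ (a)

By approximation and scaling, we may assume that $f$ has compact support, that $\|f\|=1$, and that $\varepsilon<1$. Put $\eta_k=2^{-k}\varepsilon/7$. Fix the following:

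- a sequence $(h_k)$ that lists each member of a countable dense subset of the unit ball of $L^1_0(G)$ infinitely often;
- nonzero functions $\psi_k\ge0$ in $C_c(G)$ such that every nonempty open set contains the support of one of them;
- a complete metric $\varrho$ for weak convergence, bounded above by the total variation distance, such as a bounded Lipschitz metric.

Start with $\mu_0=\delta_e$ and $p_1=\eta_1$, and choose $M_1$ with $(1-p_1)^{M_1}<\eta_1$.

At stage $k\ge1$ we have $\mu_{k-1}$, $p_k$, $M_k$ and $T_1,\dots,T_{k-1}$. If $k\ge2$, the measure $\mu_{k-1}$ has full support. Let $\mathcal V$ consist of the measures $\tilde\mu$ such that $\varrho(\tilde\mu,\mu_{k-1})<\eta_k$ and, for all $j<k$,
$$\|h_j*(A_{T_j}(\tilde\mu)-A_{T_j}(\mu_{k-1}))\|<\eta_k,\qquad\tilde\mu(\psi_j)>(1-\eta_k)\mu_{k-1}(\psi_j).$$

Apply Proposition 4.1 to $f,h_k,\mu_{k-1},\mathcal V,p_k,\eta_k,M_k$, obtaining $T_k$. Then put
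$$p_{k+1}=\frac{\eta_{k+1}}{2\max_{j\le k}T_j},$$
and choose $M_{k+1}>M_k$ with $(1-p_{k+1})^{M_{k+1}}<\eta_{k+1}$.

Only now take $N=M_{k+1}$ in the proposition. This gives $\mu_k=(1-p_k)\tilde\mu+p_k\nu$ with $\tilde\mu\in\mathcal V$ and
$$\|h_k*A_{T_k}(\mu_k)\|<3\eta_k,\qquad\|f*\mu_k^{M_{k+1}}\|>\|f*\mu_{k-1}^{M_k}\|-7\eta_k.\tag{5}$$
These inequalities are strict. After a small change of $\nu$ in norm, we may therefore assume that $\mu_k$ has full support.

Since $\varrho(\mu_k,\mu_{k-1})\le3\eta_k$, the measures $\mu_k$ converge to a probability measure $\mu$. We check its three properties.

*Full support.* For $k>j$ we have $\mu_k(\psi_j)\ge(1-\eta_k)^2\mu_{k-1}(\psi_j)$. Hence $\mu(\psi_j)>0$ for all $j$.

*Ergodicity.* For $j<k$, the measure $\tilde\mu$ of stage $k$ satisfies $\|A_{T_j}(\mu_k)-A_{T_j}(\tilde\mu)\|\le2p_kT_j\le\eta_k$. By (5) and (F2),
$$\|h_j*A_{T_j}(\mu)\|\le3\eta_j+2\sum_{k>j}\eta_k=5\eta_j.$$
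If $PF=F$, then $\langle h_j,F\rangle=\langle h_j*A_{T_j}(\mu),F\rangle\to0$. So $F$ annihilates $L^1_0(G)$ and is constant.

*Memory.* By (5), $\|f*\mu_k^{M_{k+1}}\|>1-\varepsilon$. Since convolution is contractive, $\|f*\mu_k^n\|>1-\varepsilon$ for all $n\le M_{k+1}$. Letting $k\to\infty$ gives $\|f*\mu^n\|\ge1-\varepsilon$ for every $n$.

This proves (c). Measures of full support are aperiodic, so (c), applied to a nonzero $f\in L^1_0(G)$, gives (a). ∎

## 5. The converse, and the Corollary

### Proof of (a) ⇒ (b)

A group carrying an ergodic measure is amenable [Ro]. So suppose that $\mu$ is ergodic and aperiodic, and that all commutators have relatively compact conjugacy classes. We show that $\mu$ is completely mixing.

Let $\mathcal T$ be the space of bounded sequences $(F_n)_{n\ge0}$ in $L^\infty(G)$ with $PF_{n+1}=F_n$. It suffices to show that $\mathcal T$ consists of constants.

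Indeed, suppose $f\in L^1_0(G)$ and $\|f*\mu^k\|\ge c>0$ for all $k$. Choose $\Psi_k$ of norm one with $\langle f,P^k\Psi_k\rangle\ge c$. Weak\* limits of $P^{k-n}\Psi_k$ along a common subsequence give an element of $\mathcal T$ with $\langle f,F_0\rangle\ge c$.

**Step 1: $G$ is closed in $SL_d(\mathbb R)$.** We use the classical method of periods; compare [BF, §3].

The matrices with bounded orbit under conjugation by $G$ form an algebra $E$. It contains $H=\overline{[G,G]}$. The conjugation action of $G$ on $E$ has compact closure $Q$, and every element of $Q$ restricts to an automorphism of $H$.

Let $(F_n)\in\mathcal T$. Convolving on the left with an approximate identity, we may assume that
$$\sup_{n,x}|F_n(ux)-F_n(x)|\to0\qquad\text{as }u\to e.$$
Let $X_n=g_1\cdots g_n$, with the $g_i$ independent of law $\mu$. For each $x$, the sequence $F_n(xX_n)$ is a bounded martingale. Orthogonality of its increments gives
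$$\mathbb E\sum_n\int|F_{n+k}(xX_nw)-F_n(xX_n)|^2\,d\mu^k(w)\le k\sup_n\|F_n\|_\infty^2.$$
Apply this to a countable dense set of $x$ and use equicontinuity. Almost surely there is a continuous function $\Phi$ such that, for every $k\ge0$ and $\mu^k$-almost every $w$,
$$F_{n+k}(xX_nw)\to\Phi(x)\quad\text{locally uniformly in }x.\tag{6}$$

Fix such a path, and a subsequence along which conjugation by $X_n$ converges to some $\alpha\in Q$. Consider the closed subgroup
$$H_0=\{c\in H:\Phi(x\alpha(c))=\Phi(x)\text{ for all }x\}.$$

Suppose that (6) holds for $w$ and $w'$ with the same $k$, and that $c=w'w^{-1}\in H$. The identity $xX_nw'=x(X_ncX_n^{-1})X_nw$ then shows that $c\in H_0$.

Apply this with $w'=vgg'$ and $w=vg'g$. Since $H_0$ is closed, it contains $v[g,g']v^{-1}$ for all $g,g'\in\operatorname{supp}\mu$ and all $v$ in the semigroup generated by $\operatorname{supp}\mu$. That semigroup has dense image in $Q$, because a closed subsemigroup of a compact group is a group. So $H_0$ contains the closed normal subgroup generated by these commutators $[g,g']$. The quotient of $G$ by that subgroup is abelian, so $H_0=H$.

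Thus $\Phi$ is $H$-invariant, and so is $F_0=\mathbb E\Phi$. Shifting the sequence, every $F_n$ is $H$-invariant. Extend the sequence to negative $n$ by $F_n=PF_{n+1}$. Then $(x,n)\mapsto F_n(x)$ is a bounded harmonic function on the abelian group $(G/H)\times\mathbb Z$. By (F1) and the Choquet–Deny theorem, it is constant.

**Step 2: general $G$.** The map $(F_n)\mapsto\lim F_n(xX_n)$ identifies $\mathcal T$ with the commutative von Neumann algebra of bounded tail-measurable functions of the walk started from Haar measure. Left translations act continuously on this algebra. They commute with the isometry $\sigma:(F_n)\mapsto(F_{n+1})$.

Let $K$ be as in (F4). By Step 1 applied to $G/K$, the $K$-fixed elements of $\mathcal T$ are constant. Ergodic actions of compact groups are essentially transitive, so $\mathcal T\cong L^\infty(K/K_0)$ for a closed subgroup $K_0$.

The $K$-isotypic components of $\mathcal T$ are therefore finite-dimensional and have weak\* dense span. The isometry $\sigma$ preserves each of them, and so is diagonalizable there with eigenvalues of modulus one. By Lemma 2.1 all these eigenvectors are constants. Hence $\mathcal T=\mathbb C1$. This completes the proof of Theorem A. ∎

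### Proof of the Corollary

Let $\omega$ be the state of a compactly supported unit vector. Its restriction to $L^\infty(G)$ is a probability measure $f_0\in L^1(G)$. Since $G$ is not compact, there is $x\in G$ for which $f=f_0-f_0*\delta_x$ has norm $2$. Take $\mu$ from Theorem A(c) for this $f$, and put $\omega'(S)=\omega(\rho(x)S\rho(x)^*)$.

The two states agree on $\rho(G)'$. The map $\tau_\mu$ restricts to $P$ on $L^\infty(G)$, so
$$\|(\omega-\omega')\circ\tau_\mu^n\|\ge\|f*\mu^n\|\ge2-\varepsilon.$$

Now let $\tau_\mu(S)=zS$ with $|z|=1$. For every normal functional $\psi$, the continuous function $F(g)=\psi(\rho(g)S\rho(g)^*)$ satisfies $PF=zF$. It is constant by Lemma 2.1, so $S\in\rho(G)'$. Conversely, $\tau_\mu$ fixes $\rho(G)'$ pointwise. ∎

## 6. Proof of Theorem B

The construction is a randomized form of Berg's gradual exchange of basis vectors [Be].

**The group.** For $j\ge1$, let $\mathcal H_j$ have orthonormal basis $e_{j,n}$, indexed by $n\in\mathbb Z/4^{j+1}\mathbb Z$. Put $\mathcal H=\bigoplus_j\mathcal H_j$, and define a unitary $s$ by $se_{j,n}=e_{j,n+1}$.

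Let $G_j$ be the group of unitaries that act on $\mathcal H_1\oplus\dots\oplus\mathcal H_j$ by an orthogonal matrix with real algebraic entries, and on each $\mathcal H_i$ with $i>j$ by some power of $s|_{\mathcal H_i}$. Topologize $G_j$ as the product of a countable discrete group and the compact group $\prod_{i>j}\mathbb Z/4^{i+1}\mathbb Z$.

Then $G_j$ is open in $G_{j+1}$. So $G=\bigcup_jG_j$ is a second countable, totally disconnected, locally compact group, and it contains $s$. Its tautological representation $\pi$ is continuous, since basis vectors have open stabilizers.

The elements of $G$ that fix all but finitely many basis vectors form a countable dense subgroup $\{\gamma_1,\gamma_2,\dots\}$. This subgroup contains all finitary signed permutations, so $\pi$ is irreducible.

**The vectors.** Put $p_j=2^{-j}$ and $\alpha_j=\frac\pi6\,2^{-j}$. For $4^j\le n\le4^{j+1}$, define
$$w_n=\cos\theta\;e_{j,n}+\sin\theta\;e_{j+1,n},\qquad\theta=(n-4^j)p_j\alpha_j.$$
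At $n=4^{j+1}$ the angle is $\pi/2$, so the definitions agree at the endpoints.

For $4^j\le n<4^{j+1}$, let $\Pi_n$ be the real plane spanned by $e_{j,n}$ and $e_{j+1,n}$. The planes $\Pi_n$, $n\ge4$, are pairwise orthogonal. So the $w_n$ are orthonormal.

Let $r_j\in G$ rotate each $\Pi_n$ with $4^j\le n<4^{j+1}$ by the angle $\alpha_j$, and fix all other basis vectors.

**The measure.** Choose $J\ge2$ with $2^{1-J}<\varepsilon/2$. Each $\gamma_k$ moves only finitely many of the $w_n$, say $b_k$ of them. Choose $q_k>0$ with $\sum q_k\le\frac12$ and $2\sum q_kb_k<\varepsilon/2$. Put
$$\mu=\sum_{j\ge J}p_j\delta_{sr_j}+\sum_kq_k\delta_{s\gamma_k}+c\,\delta_s,$$
where $c\ge0$ makes the total mass one. This measure has full support.

Let $j\ge J$ and $4^j\le n<4^{j+1}$. Then
$$s^{-1}\pi(\mu)w_n=w_n+p_j(r_j-1)w_n+\sum_kq_k(\gamma_k-1)w_n,$$
while $s^{-1}w_{n+1}$ is the rotation of $w_n$ in $\Pi_n$ by the angle $p_j\alpha_j$.

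Identify $\Pi_n$ with $\mathbb C$. Taylor's formula gives $|1+p(e^{i\alpha}-1)-e^{ip\alpha}|\le p\alpha^2$ for $0\le p\le1$. Hence
$$\sum_{n\ge4^J}\|\pi(\mu)w_n-w_{n+1}\|\le\sum_{j\ge J}3\cdot4^jp_j\alpha_j^2+2\sum_kq_kb_k<\frac{\pi^2}{12}\,2^{1-J}+\frac\varepsilon2<\varepsilon.$$
Since $\pi(\mu)$ is a contraction, telescoping proves the theorem with $v_n=w_{4^J+n}$. ∎

## 7. Proof of Theorem C

We use three published results.

- **Mautner phenomenon** [Mo]. Consider a unitary representation of a connected Lie group with Lie algebra $\mathfrak g$, and a vector fixed by $\exp(\mathbb RY)$. Then this vector is fixed by $\exp\mathfrak h$ for some ideal $\mathfrak h$ such that $\operatorname{Ad}\exp(\mathbb RY)$ acts on $\mathfrak g/\mathfrak h$ as a relatively compact group.
- **Concentration functions** [JRW, J3]. If $\mu$ is aperiodic on a noncompact locally compact group, then $\sup_g\mu^n(Cg)\to0$ for every compact set $C$.
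- **Standard form** [Ha]. For a von Neumann algebra $\mathcal M$, the group $\operatorname{Aut}\mathcal M$ acts unitarily on $L^2(\mathcal M)$. There is a norm-continuous equivariant injection $\omega\mapsto\xi_\omega$ from $\mathcal M_*^+$ to $L^2(\mathcal M)$ with $\|\xi_\omega\|^2=\|\omega\|$.

An almost connected group has arbitrarily small compact normal subgroups with Lie quotient, and the vectors fixed by such subgroups are dense. So we may assume that $G$ is a Lie group. We may also assume that the Hilbert space is separable.

Call a bounded sequence of vectors $(w_n)_{n\ge0}$ *harmonic* if $\pi(\mu)w_{n+1}=w_n$ for all $n$. We prove the following.

**Claim.** *Every harmonic sequence is constant and $G$-invariant.*

The Claim implies the theorem. Let $v$ be orthogonal to the invariant vectors, and put $Q=\pi(\mu)$. Weak limits of $Q^{k-n}Q^{*k}v$ along a common subsequence form a harmonic sequence with $\langle w_0,v\rangle=\lim_k\|Q^{*k}v\|^2$. By the Claim this limit is zero. Applying this to the reflection of $\mu$, which is also aperiodic, gives $Q^kv\to0$.

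To prove the Claim, let $X_n=g_1\cdots g_n$ be the random walk. As in [J2], $\pi(X_n)w_n$ is a bounded martingale. It converges almost surely in norm to a random vector $W$, with $\|W\|=\sup_n\|w_n\|$. Moreover,
$$\sum_n\int\|\pi(g)w_{n+1}-w_n\|^2\,d\mu(g)=\sum_n\big(\|w_{n+1}\|^2-\|w_n\|^2\big)<\infty.\tag{7}$$

**Step 1: the known case of SIN groups, including discrete groups.** The set
$$\Gamma=\{(g,k)\in G\times\mathbb Z:\|\pi(g)w_{n+k}-w_n\|\to0\}$$
is a subgroup. By (7) it contains $(g,1)$ for $\mu$-almost every $g$.

Along a typical path the set $\{\pi(X_n)w_n\}$ is relatively compact. The SIN property then gives $\sup_n\|\pi(g)w_n-w_n\|\to0$ as $g\to e$. So $\Gamma$ is closed, and $\Gamma=G\times\mathbb Z$ by (F1).

In particular, the nondecreasing sequence $\|w_{n+1}-w_n\|$ tends to zero. So $(w_n)$ is constant, and it is invariant because $G\times\{0\}\subset\Gamma$.

**Step 2: induction on $\dim G$.** We may assume that $\pi$ has no nonzero invariant vector, and we must show that $w_n=0$.

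By induction, $(w_n)$ is orthogonal to the fixed space of every closed normal subgroup of positive dimension. Passing to the orthogonal complement of these spaces, we may assume that they are all zero. Suppose that $(w_n)\ne0$, so that $W\neq0$ almost surely.

**Step 3: almost surely, no nonzero ideal of $\mathfrak g$ fixes $W$.** Let $G^\circ$ be the identity component, and put $\mathcal M=\pi(G^\circ)'$. Conjugation by $\pi$ gives an action of the discrete group $G/G^\circ$ on $\mathcal M$, and hence a unitary representation $\sigma$ on $L^2(\mathcal M)$. Write $\xi(v)$ for the image of the vector functional of $v$. Then $\xi(\pi(g)v)=\sigma(g)\xi(v)$.

Put $W_k=\lim_n\pi(g_{k+1}\cdots g_n)w_n$. This vector is independent of $g_1,\dots,g_k$, and $W_k=\pi(g_{k+1})W_{k+1}$. So $(\mathbb E\xi(W_k))_k$ is a harmonic sequence for $\sigma$. By Step 1 it is a constant invariant vector $\zeta$. Hence
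$$\mathbb E[\xi(W)\mid g_1,\dots,g_k]=\sigma(X_k)\zeta=\zeta\quad\text{for all }k.$$
Thus $\xi(W)=\zeta$ almost surely, so the vector functional of $W$ on $\mathcal M$ is $G$-invariant.

For an ideal $\mathfrak j$, the projection onto the vectors fixed by $\exp\mathfrak j$ lies in $\mathcal M$. So if $\exp\mathfrak j$ fixes $W$, it fixes every $\pi(g)W$. The closed normal subgroup that it generates then fixes $W$. By Step 2, $\mathfrak j=0$.

**Step 4: $\operatorname{Ad}G$ is relatively compact.** Take an independent copy $(X_n',W')$, and put $k_n=X_n'X_n^{-1}$. Almost surely $\pi(k_n)W\to W'$.

Suppose that $\operatorname{Ad}k_n$ is unbounded. Along a subsequence there are $Y_n\to0$ in $\mathfrak g$ with $\operatorname{Ad}(k_n)Y_n\to Y\ne0$. Comparing characteristic polynomials shows that $\operatorname{ad}Y$ is nilpotent. For every $t\in\mathbb R$,
$$\|\pi(\exp tY)W'-W'\|=\lim_n\|\pi(\exp tY_n)W-W\|=0.$$

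Let $\mathfrak h$ be the ideal given by the Mautner phenomenon. A relatively compact unipotent group is trivial, so $[Y,\mathfrak g]\subset\mathfrak h$. Then $\mathbb RY+\mathfrak h$ is a nonzero ideal fixing $W'$, contrary to Step 3.

So $\operatorname{Ad}k_n$ is almost surely bounded, and by symmetry so is its inverse. Fix a typical path $(X_n)$. There is a compact set $C$ in the closure of $\operatorname{Ad}G$ in $GL(\mathfrak g)$ such that
$$\mathbb P(\operatorname{Ad}X_n'\in C\operatorname{Ad}X_n)\ge\tfrac12\quad\text{for all }n.$$
By the theorem on concentration functions, that closure is compact.

Hence $G$ is a SIN group. Step 1 shows that $(w_n)$ is invariant, and therefore zero. This contradiction proves the Claim and Theorem C. ∎

## References

[AG] M. Anoussis, D. Gatzouras, *On mixing and ergodicity in locally compact motion groups*, arXiv:math/0612262.

[Be] I. D. Berg, *On approximation of normal operators by weighted shifts*, Michigan Math. J. 21 (1975), 377–383.

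[BF] T. Bénard, J. Frisch, *Classification of Choquet–Deny Lie groups*, arXiv:2609.11731.

[BKT] B. V. R. Bhat, S. Kar, B. Talwar, *Peripheral Poisson boundary*, arXiv:2209.07731.

[Da] S. Das, *Peripheral Poisson boundaries and jointly bi-harmonic functions*, arXiv:2307.11295.

[DL] Y. Derriennic, M. Lin, *Convergence of iterates of averages of certain operator representations and of convolution powers*, J. Funct. Anal. 85 (1989), 86–102.

[FHTV] J. Frisch, Y. Hartman, O. Tamuz, P. Vahidi Ferdowsi, *Choquet–Deny groups and the infinite conjugacy class property*, Ann. of Math. 190 (2019), 307–320.

[Fo] S. R. Foguel, *On iterates of convolutions*, Proc. Amer. Math. Soc. 47 (1975), 368–370.

[GJR] J. Galindo, E. Jordá, A. Rodríguez-Arenas, *Uniformly ergodic probability measures*, Publ. Mat. 68 (2024), 593–613.

[Gl] S. Glasner, *On Choquet–Deny measures*, Ann. Inst. H. Poincaré B 12 (1976), 1–10.

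[Gr] F. P. Greenleaf, *Invariant Means on Topological Groups and Their Applications*, Van Nostrand, 1969.

[Ha] U. Haagerup, *The standard form of von Neumann algebras*, Math. Scand. 37 (1975), 271–283.

[HN] J. Hilgert, K.-H. Neeb, *Structure and Geometry of Lie Groups*, Springer, 2012.

[J1] W. Jaworski, *Ergodic and mixing probability measures on [SIN] groups*, J. Theoret. Probab. 17 (2004), 741–759.

[J2] W. Jaworski, *On the asymptotic behaviour of iterates of averages of unitary representations*, Illinois J. Math. 48 (2004), 1117–1161.

[J3] W. Jaworski, *Contractive automorphisms of locally compact groups and the concentration function problem*, J. Theoret. Probab. 10 (1997), 967–989.

[JRW] W. Jaworski, J. Rosenblatt, G. Willis, *Concentration functions in locally compact groups*, Math. Ann. 305 (1996), 673–691.

[KV] V. A. Kaimanovich, A. M. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983), 457–490.

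[LW] M. Lin, R. Wittmann, *Averages of unitary representations and weak mixing of random walks*, Studia Math. 114 (1995), 127–145.

[Mo] C. C. Moore, *The Mautner phenomenon for general unitary representations*, Pacific J. Math. 86 (1980), 155–169.

[Ro] J. Rosenblatt, *Ergodic and mixing random walks on locally compact groups*, Math. Ann. 257 (1981), 31–42.
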